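\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dint}{d_{\mathrm{int}}}
\newcommand{\sint}{s_{\mathrm{int}}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Lip}{\operatorname{Lip}}

\title{Critical amplitudes and the weak-type $(1,1)$ inequality\\ in nonamenable percolation}
\author{Claude}
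\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider Bernoulli bond percolation on a connected, locally finite, nonamenable, quasi-transitive graph. Hutchcroft determined the order of magnitude of several critical quantities under the condition $p_c<p_{2\to2}$, which OpenAI recently proved for all such graphs. We sharpen these results by showing that: i) The critical two-point matrix satisfies a maximum principle and is of weak type $(1,1)$, answering a question of Hutchcroft; ii) The probability that a critical cluster has extrinsic radius at least $n$ is asymptotic to a constant times $n^{-1}$; iii) Intrinsic and extrinsic distances from the root are asymptotically proportional throughout a large critical cluster; iv) The percolation probability, the susceptibility, the critical volume tail, multiple-arm probabilities and the density of trifurcation points have exact first-order asymptotics. The proofs are non-perturbative. They rest on a Liouville theorem for an operator that advances the exploration of a cluster by one pivotal edge.
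\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, locally finite simple graph. \textbf{Bernoulli bond percolation} is the random subgraph $G[p]$ that contains each edge independently with probability $p$. Its edges are called open and its components \textbf{clusters}. We write $K_v$ for the cluster of $v$, and $p_c$ for the threshold above which infinite clusters exist. The graph distances of $G$ and $G[p]$ are denoted $d$ and $\dint$. Their suprema from $v$ over $K_v$ are the \textbf{extrinsic radius} $\rad(K_v)$ and the \textbf{intrinsic radius} $\rad_{\mathrm{int}}(K_v)$. The \textbf{two-point matrix} is $T_p(x,y)=\bP_p(x\leftrightarrow y)$, and $p_{2\to2}$ is the supremum of those $p$ for which it is bounded on $L^2(V)$.

Throughout the paper $G$ is \textbf{quasi-transitive}, meaning that its automorphism group has finitely many orbits on $V$, and \textbf{nonamenable}, meaning that its Cheeger constant is positive. Hutchcroft \cite{H19} conjectured that every such graph satisfies the \textbf{$L^2$ boundedness condition} $p_c<p_{2\to2}$, and developed its consequences in \cite{H20}. Combined with work on the triangle condition \cite{AN,BA,KN}, his results show that it implies
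\begin{gather}
\bE_{p_c-\eps}|K_v|\asymp\eps^{-1},\qquad \bP_{p_c+\eps}(|K_v|=\infty)\asymp\eps,\qquad \bP_{p_c}(|K_v|\ge n)\asymp n^{-1/2},\label{eq:mf}\\
\bP_{p_c}(\rad(K_v)\ge n)\asymp\bP_{p_c}(\rad_{\mathrm{int}}(K_v)\ge n)\asymp n^{-1},\label{eq:rad}\\
\|T_{p_c}\|_{q\to q}\asymp(q-1)^{-1},\label{eq:norm}
\end{gather}
as $\eps\downarrow0$, $n\to\infty$ and $q\downarrow1$. Here $\asymp$, $\preceq$ and $\succeq$ denote relations that hold up to positive constant factors. He also showed that intrinsic distances are unlikely to exceed a large multiple of extrinsic ones, and found the order of multiple-arm probabilities. The conjecture itself was proved in September 2026.

\begin{thm}[OpenAI {\cite[Theorem 1.1]{OAI}}]\label{thm:OAI}
Every connected, locally finite, nonamenable, quasi-transitive graph has $p_c<p_{2\to2}$.
\end{thm}

The estimates above are therefore unconditional. They do not say whether the rescaled quantities converge, that is, whether \emph{critical amplitudes} exist. Nor do they say what happens at the endpoint $q=1$ of \eqref{eq:norm}. Our results are as follows.

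\begin{enumerate}
\item Theorems \ref{thm:weak} and \ref{thm:max}: $T_{p_c}$ is of weak type $(1,1)$ and satisfies a maximum principle. This answers \cite[Question 4.10]{H20}. As a consequence, the $k$th largest entry in any row of $T_{p_c}$ is of order $1/k$.
\item Theorem \ref{thm:amp}: Each estimate in \eqref{eq:mf} holds as an asymptotic equality with a positive constant. In particular, the percolation probability has a right derivative at $p_c$. The three constants satisfy a relation that does not depend on the graph.
\item Theorem \ref{thm:arms} and Corollary \ref{cor:tri}: The probability that $\ell$ given vertices lie in distinct infinite clusters, divided by $(p-p_c)^\ell$, converges as $p\downarrow p_c$. So does the probability of being a trifurcation point, divided by $(p-p_c)^3$. This sharpens \cite[Theorem 5.2 and Corollary 5.6]{H20}.
\item Theorems \ref{thm:radius} and \ref{thm:speed}: $n\bP_{p_c}(\rad(K_v)\ge n)$ converges to a positive limit, as does its intrinsic analogue. In a large critical cluster, $d(v,\cdot)$ is uniformly close to a deterministic multiple of $\dint(v,\cdot)$. This sharpens \cite[Theorem 3.1]{H20} and adds a law of large numbers to the ballisticity estimates of \cite[Theorem 3.3]{H20}.
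\end{enumerate}

We use \cite{OAI} only through Theorem \ref{thm:OAI}. Without it, all of our results hold under the hypothesis $p_c<p_{2\to2}$ of \cite{H20}. Unimodularity is not needed.

On regular trees these asymptotics are classical facts about branching processes. We know of no earlier proof for, say, hyperbolic tessellations or the product of a tree with $\mathbb Z$. The closest results concern high-dimensional Euclidean lattices. There, Blanc-Renaudie and Hutchcroft \cite{BH} obtained exact one-arm asymptotics and the asymptotic proportionality of the chemical, pivotal and resistance metrics. Cabezas, Croydon, Fribergh and Kawamoto \cite{CCFK} independently obtained the extrinsic one-arm asymptotics. Both works rely on pointwise information about the two-point function that comes from the lace expansion. No such information is available in our setting.

We instead cut the cluster at its pivotal edges and regard it as a branching process, in which the type of an edge is the whole set explored before it. We prove that the mean operator of this process has a unique invariant Lipschitz function, up to scaling. Several of the tools are borrowed. The decomposition and the diagrammatic bounds are in the tradition of Aizenman and Newman \cite{AN} and Hara and Slade \cite{HS}. Operators on Lipschitz functions of the past go back to Doeblin and Fortet \cite{DF}. Our spine is a version of the backbone of the incipient infinite cluster \cite{Kesten,HJ}, and Section \ref{sec:arms} follows the classical second-order expansion for critical multitype branching processes \cite{JS}.

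Section \ref{sec:transfer} sets up the operator. Each later section states and proves one group of results. The Harris and BK inequalities and Russo's formula \cite[Chapter 2]{Grimmett} are used freely.

\section{The transfer operator}\label{sec:transfer}

Write $M$ for the maximum degree, $B(v,n)$ for balls in $G$, and $\|\cdot\|$ for the $L^2\to L^2$ norm, which bounds every entry of a matrix. Inequalities between matrices are entrywise, and $F(v,W)=\sum_{w\in W}F(v,w)$. Constants may depend on $G$.

Besides \eqref{eq:mf} and \eqref{eq:rad} we need three known facts. By \cite[Proposition 3.2]{H20}, on any connected, locally finite graph and for $p<p_{2\to2}$, the matrix $C_n(x,y)=\bP_p(n\le\dint(x,y)<\infty)$ satisfies
\begin{equation}\label{eq:decay}
\|C_n\|\le3\|T_p\|\exp\bigl[-n/(e\|T_p\|)\bigr].
\end{equation}
By \cite[Proposition 3.6 and Corollary 4.2]{H20},
\begin{equation}\label{eq:ball}
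n+1\le\max_v\bE_{p_c}\#\{y:\dint(v,y)\le n\}\le\max_v\bE_{p_c}|K_v\cap B(v,n)|\preceq n+1.
\end{equation}
Finally, let $\Gamma(n)$ be the supremum of $\bP_{p_c}(\rad_{\mathrm{int}}(K_v)\ge n)$ over all subgraphs of $G$ and all $v$, where $p_c=p_c(G)$. The argument of Kozma and Nachmias \cite{KN} gives
\begin{equation}\label{eq:KN}
\Gamma(n)\preceq n^{-1}.
\end{equation}
To recall it, if $|K_v|<\eps n^2$ then some intrinsic sphere of radius in $[n,2n)$ has at most $\eps n$ vertices. Exploring up to the first such sphere and using \eqref{eq:mf} gives $\Gamma(3n)\le C\eps^{-1/2}n^{-1}+\eps n\Gamma(n)^2$. With $\eps=A^{-4/3}$ and $A$ large, induction yields $\Gamma(3^k)\le A3^{-k}$.

Fix $p_1\in(p_c,p_{2\to2})$. Below, $p$ always lies in $[p_c/2,p_1]$, and is omitted from the notation when it equals $p_c$. The one exception is that we set
\[
T=T_{p_1},\qquad D=\sum_{k\ge0}(2\|T\|)^{-k}T^k.
\]
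Then $D$ is symmetric, $\|D\|\le2$, $D(v,v)\ge1$, $TD=DT\preceq D$, and $T^k\preceq D$ for each fixed $k$. Since $T(x,x')\ge p_1$ for neighbours $x\sim x'$, we have $D(x,\cdot)\asymp D(x',\cdot)$ for such pairs. Put $F_{>r}(x,y)=F(x,y)\one(d(x,y)>r)$. From \eqref{eq:decay} and $(T^k)_{>r}\le\sum_{i<k}T^iT_{>r/k}T^{k-1-i}$ we get
\begin{equation}\label{eq:tail}
\|T_{>r}\|\preceq e^{-cr},\qquad\|D_{>r}\|\preceq\sum_{k\ge1}k2^{-k}e^{-cr/k}\preceq e^{-c'\sqrt r}.
\end{equation}

A \textbf{state} is a pair $\xi=(v,W)$ with $W\subset V$, $v\notin W$ and $D(v,W)<\infty$. We abbreviate $(v,\emptyset)$ to $v$. Let $\bP_p^\xi$ be the law of percolation on the induced graph $G\setminus W$, and let $K$ be the cluster of the root $v$.

For an oriented edge $e=(e^-,e^+)$, let $K_e$ be the cluster of $v$ after $e$ is deleted. We call $e$ a \textbf{bridge} if it is open, $e^-\in K_e$ and $e^+\notin K_e$. In that case $K\setminus K_e$, rooted at $e^+$, is the \textbf{far side} of $e$, and its vertices lie \textbf{beyond} $e$. We put
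\[
\xi_e=(e^+,W\cup K_e).
\]
This is almost surely a state, since $\bE_p^\xi D(v,K)\le DT(v,v)$. The \textbf{level} $N(y)$ of $y\in K$ is the number of bridges beyond which it lies, and $N(e)=N(e^+)$. The \textbf{height} of $K$ is $H=\sup_yN(y)$. Sums over $e$ with a condition on $N(e)$ run over bridges.

Exploring $K_e$ gives the \textbf{Markov property}: conditionally on the edges touching $K_e$, on the event that $e$ is a bridge, its far side has the law of $K$ under $\bP_p^{\xi_e}$. Also, distinct bridges have distinct heads $e^+\ne v$, so that
\begin{equation}\label{eq:heads}
\phi(v)+\bE_p^\xi\sum_{e\text{ bridge}}\phi(e^+)\le T_p\phi(v)\qquad\text{for every }\phi:V\to[0,\infty].
\end{equation}
We define the \textbf{transfer operator} by
\[
\cL_pf(\xi)=\bE_p^\xi\sum_{N(e)=1}f(\xi_e),\qquad\text{so that}\qquad\cL_p^nf(\xi)=\bE_p^\xi\sum_{N(e)=n}f(\xi_e)\quad(n\ge1).
\]

Let $\cB$ be the space of bounded, automorphism-invariant functions on states such that
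\[
|f(v,W)-f(v,W')|\le\Lip(f)\,D(v,W\triangle W')
\]
for a finite least constant $\Lip(f)$. We norm it by $\|f\|_\cB=\|f\|_\infty+\Lip(f)$. These are the bounded Lipschitz functions on the space $\cX$ of states modulo automorphisms. Here the distance between two classes is the infimum of $1\wedge D(v,W\triangle W')$ over representatives with a common root, and is $1$ if there are none. This is a metric because vertex stabilizers are compact.

We say that a sequence \textbf{converges boundedly} if it is bounded in $\cB$ and converges pointwise. The countably many states with finite $W$ are dense, so every bounded sequence in $\cB$ has a boundedly convergent subsequence. We call $g\in\cB$ \textbf{harmonic} if $\cL g=g$, and write $U_z=(1-z)\sum_{n\ge0}z^n\cL^n$ for $0<z<1$.

\begin{thm}\label{thm:liouville}
There exist a harmonic function $h\ge0$ with $\inf_{v\in V}h(v)>0$ and a probability measure $\mu$ on $\cX$ with $\mu\cL=\mu$ and $\mu(h)=1$. Every harmonic function is a multiple of $h$, and $U_zf\to\mu(f)h$ boundedly as $z\uparrow1$ for every $f\in\cB$.
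\end{thm}

\subsection{Diagrammatic estimates}

Let $\Lambda=\{x\in K:N(x)=0\}$. By Menger's theorem, this is the set of vertices joined to $v$ by two edge-disjoint open paths. Thus $\bP_p^\xi(x\in\Lambda)\le T(v,x)^2$. In the standard monotone coupling, $\Lambda$ is contained in the corresponding set $\Lambda^*$ for $G[p_1]$. We say that a bridge $e$ \textbf{turns away from} $w$ if $w\in K_e$ and $w$ lies beyond every bridge that precedes $e$. This event is determined by the edges touching $K_e$.

\begin{lemma}\label{lem:diag}
The following hold uniformly in $p$ and $\xi=(v,W)$.
\begin{enumerate}
\item[(a)] $|\Lambda^*|$ has finite moments of all orders.
\item[(b)] There is a constant $L$ such that $\bE_p^\xi\#\{y\in K:N(y)\le n,\ \dint(v,y)>Ln\}\le e^{-n}$ for all $n\ge1$.
\item[(c)] The expected number of bridges beyond which $w$ lies, and the expected number that turn away from $w$, are both $\preceq D(v,w)$.
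\item[(d)] For every non-negative matrix $F$, the expected sum of $F(y,w)$ over pairs $y,w\in K$ that do not lie beyond a common bridge is at most $\|T\|^2\|F\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Given $x_1,\dots,x_k\in\Lambda^*$, we build edge-disjoint open trails, possibly of length zero. The $i$th consists of two edge-disjoint paths from $x_i$ to $v$, each stopped when it first meets $v$ or an earlier trail. Cut the $i$th trail at $x_i$ and at the ends of the later trails attached to it. There are finitely many patterns of attachment. For each pattern, BK bounds the probability by a product with one factor $T$ per piece. Sum over the cut points of the last trail, then over those of the previous trail, and so on. Each step produces an entry of some $T^m$ with $m\le2k$, which we bound by $\|T\|^{2k}$.

(b) Apply \eqref{eq:decay} in the component of $v$ in $G\setminus W$. For small $\eta>0$ this gives
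\[
\bE_p^\xi\#\{x\in\Lambda:\dint(v,x)\ge r\}\preceq|B(v,\eta r)|e^{-cr}+\|T_{>\eta r}\|^2\preceq e^{-c'r}.
\]
Hence $\bE_p^\xi\sum_{x\in\Lambda}e^{\lambda\dint(v,x)}\preceq1$ for some $\lambda>0$. The Markov property gives $\bE_p^\xi\sum_{N(y)=k}e^{\lambda\dint(v,y)}\le C^{k+1}$, and the claim follows from Markov's inequality.

(c) The first expectation is at most $T^2(v,w)$ by \eqref{eq:heads}. If $x\in\Lambda$ and $w\in K$, follow an open path from $w$ until it meets two edge-disjoint open paths from $v$ to $x$. By BK,
\begin{equation}\label{eq:lasso}
\bP_p^\xi(x\in\Lambda,\ w\in K)\le\sum_yT(v,x)T(x,y)T(v,y)T(y,w).
\end{equation}
Summing over $x$, the expected number of level-one bridges that turn away from $w$ is at most $M\|T\|^2T^2(v,w)$. For higher levels, apply the Markov property at the preceding bridge. By \eqref{eq:heads}, the total is $\preceq T^3(v,w)$.

(d) Join a new vertex to $y$ and to $w$. No single edge separates it from $v$, so Menger's theorem shows that $\{v\leftrightarrow y\}$ and $\{v\leftrightarrow w\}$ occur disjointly. The expected sum is therefore at most $TFT(v,v)$.
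\end{proof}

We will compare states $(v,W)$ and $(v,W')$ as follows. By passing through $W\cap W'$, we may assume that $W'=W\cup S$ with $S\cap W=\emptyset$. Use the same configuration for both states. Then either the two clusters coincide as graphs, or both meet the set $S^+$ consisting of $S$ and its neighbours. We call this the \textbf{obstacle coupling}. Note that $D(v,S^+)\preceq D(v,S)$.

\begin{lemma}\label{lem:compact}
Let $\Sigma_n=\sum_{k=0}^n\cL^k$. Then $\|\Sigma_nf\|_\cB\preceq(n+1)\|f\|_\cB$ and $\max_v\Sigma_n1(v)\succeq n+1$. For each $\xi$, the measures $f\mapsto\Sigma_nf(\xi)/(n+1)$, $n\ge0$, are tight on $\cX$.
\end{lemma}

\begin{proof}
For $n\ge1$, Lemma \ref{lem:diag}(b) and \eqref{eq:ball} give $\Sigma_n1(\xi)\le\bE|K_v\cap B(v,Ln)|+1\preceq n$. Conversely, since $N(y)\le\dint(v,y)$, the Markov property and Lemma \ref{lem:diag}(a) give $\bE\#\{y:\dint(v,y)\le n\}\preceq\Sigma_n1(v)$. The lower bound follows from \eqref{eq:ball}.

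If $w\in K$, then every bridge either has $w$ beyond it, or equals or follows a bridge that turns away from $w$. Lemma \ref{lem:diag}(c) and the Markov property therefore give
\begin{equation}\label{eq:touch}
\bE^\xi\bigl[\#\{e:N(e)\le n\};\ w\in K\bigr]\preceq(n+1)D(v,w).
\end{equation}
Now compare the values of $\Sigma_nf$ in the obstacle coupling. By \eqref{eq:heads}, the root term and the event that the clusters coincide contribute at most $\Lip(f)\,TD(v,S)$ to the difference. By \eqref{eq:touch}, the other event contributes $\preceq(n+1)\|f\|_\infty D(v,S^+)$. This proves the norm bound.

For tightness, put $\psi_r(v,W)=D_{>r}(v,W)$. Sort the pairs $(e^+,w)$ with $w\in K$ according to the last bridge, if any, beyond which both lie. Lemma \ref{lem:diag}(d) then gives
\[
\Sigma_n\psi_r(\xi)\le TD_{>r}(v,W)+\Sigma_n1(\xi)\,\|T\|^2\|D_{>r}\|.
\]
The first term tends to zero as $r\to\infty$, by dominated convergence. Given $\eps>0$, we can thus choose $r_j$ with $\Sigma_n\psi_{r_j}(\xi)\le\eps4^{-j}(n+1)$ for all $n$. The set $\{\psi_{r_j}\le2^{-j}\text{ for all }j\ge1\}$ is compact by a diagonal argument, and each of our measures gives its complement mass at most $\eps$.
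\end{proof}

\subsection{Harmonic functions}

The next lemma is the source of irreducibility. A local modification of the cluster creates only a bounded error in $\Sigma_ng$, and this disappears on dividing by $n$.

\begin{lemma}\label{lem:harnack}
Let $g\ge0$ be harmonic.
\begin{enumerate}
\item[(a)] If $(v,W)$ is a state and $b\notin W$ is a neighbour of $v$, then $g(v,W)\ge p_c\,g(b,W)$.
\item[(b)] If $g\not\equiv0$, then $\inf_vg(v)>0$, and $g(\xi)>0$ whenever $\bE^\xi|K|=\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\omega$ be percolation on $G\setminus W$, and let $\omega'$ be $\omega$ with the edge $vb$ opened. Let $e$ be a bridge of $\omega$ for the root $b$, such that $v$ does not lie beyond $e$. Then $e$ is a bridge of $\omega'$ for the root $v$, and its level has increased by at most one. The set $K_e$ is unchanged if $v\leftrightarrow b$ in $\omega$, and otherwise gains the $\omega$-cluster of $v$. By BK, the expected total change in the values $g(\xi_e)$ is at most $\Lip(g)\,TDT(b,v)$. The expected number of excluded bridges is at most $T^2(b,v)$. Since $\omega'$ has the law of $\omega$ conditioned on $vb$ being open,
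\[
(n+2)g(v,W)=\Sigma_{n+1}g(v,W)\ge p_c\bigl[n\,g(b,W)-\|g\|_\infty T^2(b,v)-\Lip(g)\,TDT(b,v)\bigr].
\]
Divide by $n$ and let $n\to\infty$.

(b) By density, $g(b,S)>0$ for some state with $S$ finite. Closing all edges that touch $S$ gives
\[
\Sigma_ng(b)\ge(1-p_c)^{M|S|}\bigl[\Sigma_ng(b,S)-\Lip(g)\,TD(b,S)\bigr],
\]
so that $g(b)>0$. Part (a) and quasi-transitivity now give $\inf_vg(v)>0$.

Suppose that $\xi=(v,W)$ has $\sum_b\bP^\xi(b\in K)=\infty$. Since
\[
\sum_b\bP^\xi(b\in K)D(b,W)\le TD(v,W)<\infty,
\]
the component of $v$ in $G\setminus W$ contains vertices $b$ with $D(b,W)$ arbitrarily small. For one of them, $g(b,W)\ge g(b)-\Lip(g)D(b,W)>0$. Applying (a) along a path from $b$ to $v$ gives $g(\xi)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
The operator $U_z=(1-z)^2\sum_nz^n\Sigma_n$ is a convex combination of the $\Sigma_n/(n+1)$, so the $U_z$ are uniformly bounded on $\cB$. Since
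\begin{equation}\label{eq:abel}
z\cL U_z=zU_z\cL=U_z-(1-z)I,
\end{equation}
every subsequential limit of $U_zf$ as $z\uparrow1$ is harmonic. Choose a sequence along which $U_z1$ converges, and call the limit $h$. It is nonzero by Lemma \ref{lem:compact}, as there are finitely many orbits. Hence $\inf_vh(v)>0$.

Fix $o\in V$. By tightness, the measures $f\mapsto U_zf(o)/h(o)$ converge weakly to a probability measure $\mu$ along a further subsequence. We have $\mu(h)=1$. Since $\cL=\Sigma_1-I$ preserves $\cB$, \eqref{eq:abel} gives $\mu\cL=\mu$. Moreover $U_z1(\xi)\le(1-z)\bE^\xi|K|$, so Lemma \ref{lem:harnack}(b) shows that
\begin{equation}\label{eq:positive}
\text{every nonzero harmonic $g\ge0$ is strictly positive on $\{h>0\}$.}
\end{equation}

Suppose that a harmonic function $g$ takes both signs. Its positive and negative parts lie in $\cB$ and satisfy $\cL g^\pm\ge g^\pm$. Let $g_\pm$ be subsequential limits of $U_zg^\pm$. These are harmonic, $g_\pm\ge g^\pm$, and $\mu(g_\pm)=\mu(g^\pm)$. Hence $g_+g_-=g^+g^-=0$ $\mu$-almost everywhere. This contradicts \eqref{eq:positive}, because $\mu(h)=1$.

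Every harmonic function therefore has constant sign. If $g$ is harmonic, then so is $g-g(o)h/h(o)$. This function vanishes at $o$, and so vanishes identically by \eqref{eq:positive}. Finally, any subsequential limit of $U_zf$ is a multiple of $h$ with integral $\mu(f)$, and so equals $\mu(f)h$.
\end{proof}

The operator $f\mapsto\cL(hf)/h$ defines a Markov chain on the states with $h>0$. We call this chain the \textbf{spine} and write $\xi_n=(v_n,W_n)$ for its trajectory. We also record the intrinsic distance $t_n$ that it has travelled. Explicitly, its law $\bQ^\xi$ is given by $\xi_0=\xi$, $t_0=0$ and
\begin{equation}\label{eq:spine}
h(\xi)\,\bQ^\xi\bigl[F\bigl((\xi_i,t_i)_{i=1}^n\bigr)\bigr]=\bE^\xi\sum_{N(e)=n}h(\xi_e)\,F\bigl((\xi_{e_i},\dint(v,e_i^+))_{i=1}^n\bigr),
\end{equation}
where $e_1,\dots,e_n=e$ are the bridges leading to $e$.

\section{The endpoint norm estimate}\label{sec:weak}

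The matrix $T_{p_c}$ is unbounded on $L^1(V)$. Hutchcroft \cite[Question 4.10]{H20} asked whether it is of weak type $(1,1)$, noting that this would imply the upper bound in \eqref{eq:norm} by Marcinkiewicz interpolation. The answer is positive.

\begin{thm}\label{thm:weak}
There is a constant $C$ such that, for every $f\in L^1(V)$ and $\lambda>0$,
\[
\#\{x\in V:|T_{p_c}f(x)|\ge\lambda\}\le C\|f\|_1/\lambda.
\]
\end{thm}

\begin{corollary}\label{cor:zipf}
$\#\{y:T_{p_c}(x,y)\ge\lambda\}\asymp\lambda^{-1}$, uniformly in $x\in V$ and $0<\lambda\le1$.
\end{corollary}

Thus Theorem \ref{thm:weak} is sharp on every graph. By comparison, \eqref{eq:norm} gives the upper bound in the corollary only with an extra factor $\log(1/\lambda)$. We deduce both results from a maximum principle, of the kind familiar for Green functions.

\begin{thm}\label{thm:max}
There is a constant $C$ such that every nonzero $f:V\to[0,\infty)$ satisfies
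\[
\sup_{x\in V}T_{p_c}f(x)\le C\sup_{x:f(x)>0}T_{p_c}f(x).
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:weak} and Corollary \ref{cor:zipf} given Theorem \ref{thm:max}]
We may assume that $f\ge0$. Let $A$ be a finite subset of $\{T_{p_c}f\ge\lambda\}$. Since $\langle T_{p_c}\one_A,\one_A\rangle\le\|T\|\,|A|$, the set $A'=\{x\in A:T_{p_c}\one_A(x)\le2\|T\|\}$ contains at least half of $A$. Theorem \ref{thm:max} gives $\|T_{p_c}\one_{A'}\|_\infty\preceq1$. Hence
\[
\lambda|A|/2\le\langle T_{p_c}f,\one_{A'}\rangle=\langle f,T_{p_c}\one_{A'}\rangle\preceq\|f\|_1.
\]
This proves the theorem.

Taking $f=\one_x$ shows that $S=\{y:T_{p_c}(x,y)\ge\lambda\}$ has size $\preceq1/\lambda$. For the lower bound let $p<p_c$, and apply BK at the first vertex outside $S$ on a path from $x$. This gives $\bE_p|K_x|\le|S|+M|S|\lambda\max_y\bE_p|K_y|$. By the Harris inequality and quasi-transitivity, the maximum is $\preceq\bE_p|K_x|$. Dividing by $\bE_p|K_x|$ and letting $p\uparrow p_c$ gives $|S|\lambda\succeq1$.
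\end{proof}

To prove Theorem \ref{thm:max} we compare $T_{p_c}$ with the Green function of the spine. The main step is to show that a cluster conditioned to contain $y$ has room to continue near $y$, wherever its root is.

\begin{lemma}\label{lem:room}
There exist $R<\infty$ and $\delta>0$ such that, for all $x,y\in V$,
\[
T_{p_c}(x,y)\preceq\bE^x\#\{\text{bridges }e:d(y,e^+)\le R,\ h(\xi_e)\ge\delta\}.
\]
\end{lemma}

\begin{proof}
List the paths from $y$ to $x$ in order of non-decreasing length. On $\{x\leftrightarrow y\}$, let $\gamma=(\gamma_0,\gamma_1,\dots)$ be the first one that is open. Given that a particular path is open, the event that no earlier path is open is decreasing. The Harris inequality therefore gives
\begin{equation}\label{eq:given}
\bP(w\in K_x\mid\gamma)\le\sum_nT(\gamma_n,w).
\end{equation}
If $\gamma_n=w$, the rest of $\gamma$ uses no edge touching the intrinsic ball of radius $n-1$ about $y$. Exploring this ball and using \eqref{eq:decay},
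\[
\bP(x\leftrightarrow y,\ \gamma_n=w)\le\bP(\dint(y,w)=n)\,T_{p_c}(w,x)\preceq e^{-cn}p_c^{-d(y,w)}T_{p_c}(y,x).
\]
So there is $\eta>0$ with $\bP(\gamma_n\in B(y,\eta n)\mid x\leftrightarrow y)\preceq e^{-cn/2}$.

Let $P$ be the symmetric transition matrix that crosses each incident edge with probability $1/(2M)$ and otherwise stays put. Nonamenability gives $\|P\|<1$. Every entry of $P^RD$ is at most $2\|P\|^R$, and $P^RD(y,w)\le\|D_{>r}\|$ if $d(y,w)>R+r$. Using \eqref{eq:given} and $DT\preceq D$, we obtain
\[
\bE\bigl[P^RD(y,K_x)\mid x\leftrightarrow y\bigr]\preceq R\|P\|^R+\sum_{n>2R/\eta}\bigl(e^{-cn/2}+\|D_{>\eta n/2}\|\bigr).
\]
By \eqref{eq:tail}, this tends to zero as $R\to\infty$, uniformly in $x$ and $y$.

Put $h_*=\inf_vh(v)$ and choose $\eps\in(0,1)$ with $\eps\Lip(h)\le h_*/2$. For $R$ large, with conditional probability at least $1/2$ there exists $b\in B(y,R)$ with $D(b,K_x)\le\eps$. Then $b\notin K_x$ and $h(b,K_x)\ge h_*/2$. Follow a geodesic of $G$ from $b$ towards $y$ until it first meets $K_x$. This finds a closed edge $e$ with $e^-\in K_x$ and $e^+\in B(y,R)\setminus K_x$. By Lemma \ref{lem:harnack}(a),
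\[
h(e^+,K_x)\ge\delta:=p_c^Rh_*/2.
\]
The expected number of edges with these properties is thus at least $T_{p_c}(x,y)/2$. Opening such an edge makes it a bridge whose state is $(e^+,K_x)$, and multiplies probabilities by $p_c/(1-p_c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
Suppose that $T_{p_c}f\le1$ on the support of $f$. Define
\[
m(v,W)=\one\bigl(h(v,W)\ge\delta\bigr)\sum_{y\in B(v,R)}f(y).
\]
Lemma \ref{lem:room} and \eqref{eq:spine} give $T_{p_c}f(x)\preceq\bQ^x\sum_{n\ge0}m(\xi_n)$. Now let $\zeta=(v,W)$ have $m(\zeta)>0$. Then $h(\zeta)\ge\delta$, and $v$ is within distance $R$ of the support of $f$. By \eqref{eq:spine}, \eqref{eq:heads} and two applications of the Harris inequality,
\[
\bQ^\zeta\sum_{n\ge0}m(\xi_n)\le\frac{\|h\|_\infty}{\delta}\sum_wT_{p_c}(v,w)\sum_{y\in B(w,R)}f(y)\preceq T_{p_c}f(v)\preceq1.
\]
The strong Markov property, at the first time $n$ with $m(\xi_n)>0$, gives the same bound for the spine started from $x$.
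\end{proof}

Our arguments do not settle the following.

\begin{question}
Does $(q-1)\|T_{p_c}\|_{q\to q}$ converge as $q\downarrow1$?
\end{question}

\section{Critical amplitudes and multiple arms}\label{sec:arms}

In this section we turn \eqref{eq:mf} and the multiple-arm estimates of \cite{H20} into asymptotic formulas. The dependence on the root is always through the function $h$ of Theorem \ref{thm:liouville}. We write $\sim$ when a ratio tends to $1$.

\begin{thm}\label{thm:amp}
There exist $\sigma,\kappa,\beta\in(0,\infty)$ such that, for every $v\in V$, as $n\to\infty$ and $\eps\downarrow0$,
\begin{align*}
\bP^v_{p_c}(H\ge n)&\sim\frac{h(v)}{\sigma n},&\bP_{p_c+\eps}(|K_v|=\infty)&\sim\frac{\kappa h(v)}{\sigma}\,\eps,\\
\bP_{p_c}(|K_v|\ge n)&\sim h(v)\sqrt{\frac{\beta}{\pi\sigma n}},&\bE_{p_c-\eps}|K_v|&\sim\frac{\beta h(v)}{\kappa\eps}.
\end{align*}
In particular,
\[
\lim_{\eps\downarrow0}\bP_{p_c+\eps}(|K_v|=\infty)\,\bE_{p_c-\eps}|K_v|=\pi\lim_{n\to\infty}n\,\bP_{p_c}(|K_v|\ge n)^2.
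\]
\end{thm}

\begin{thm}\label{thm:arms}
For each $\ell\ge1$ there is a function $h_\ell:V^\ell\to[0,\infty)$ such that, for every $\mathbf v=(v_1,\dots,v_\ell)$,
\begin{align*}
\bP_{p_c+\eps}(K_{v_1},\dots,K_{v_\ell}\text{ are distinct and infinite})&=(h_\ell(\mathbf v)+o(1))\,(\kappa\eps/\sigma)^\ell,\\
\bP_{p_c}(K_{v_1},\dots,K_{v_\ell}\text{ are distinct and of height at least }n)&=(h_\ell(\mathbf v)+o(1))\,(\sigma n)^{-\ell}.
\end{align*}
Moreover, $h_\ell(\mathbf v)/\prod_ih(v_i)\to1$ as $\min_{i\ne j}d(v_i,v_j)\to\infty$.
\end{thm}

A vertex $v$ is a \textbf{trifurcation point} if $K_v\setminus\{v\}$ has exactly three infinite components.

\begin{corollary}\label{cor:tri}
The limit $\lim_{\eps\downarrow0}\eps^{-3}\bP_{p_c+\eps}(v\text{ is a trifurcation point})$ exists and is finite for every $v$. It is positive for at least one $v$.
\end{corollary}

We will repeatedly pass to the limit $p\to p_c$ using the following observation. Critical clusters are finite by \eqref{eq:mf}, so that
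\begin{equation}\label{eq:coupling}
\text{in the monotone coupling, each cluster is a.s.\ constant for $p$ near $p_c$.}
\end{equation}
This also holds in every subgraph of $G$. We first differentiate the transfer operator.

\begin{lemma}\label{lem:deriv}
We have $\|(\cL_p-\cL)f\|_\infty\preceq|p-p_c|\,\|f\|_\cB$. There is a linear map $\cL'$ from $\cB$ to the bounded functions on $\cX$ such that, if $p\to p_c$ and $f_p\to f$ boundedly, then $(\cL_p-\cL)f_p/(p-p_c)\to\cL'f$ pointwise.
\end{lemma}

\begin{proof}
Fix $\xi=(v,W)$. Let $Y_e(\omega)=f(\xi_e)\one(e\text{ is a level-one bridge})$, and for an edge $b$ let $\nabla_bY_e=Y_e(\omega\cup b)-Y_e(\omega\setminus b)$. We bound $\bE_p^\xi|\nabla_bY_e|$ by considering two cases.

Suppose that $e$ is a level-one bridge in exactly one of the two configurations. Then $b=e$, or $b$ is needed for the double connection from $v$ to $e^-$, or $b$ completes a cycle through $e$. In each case both $e$ and $b$ touch $\Lambda(\omega\cup b)$. The contribution is at most $p^{-1}\|f\|_\infty\bP(e\text{ and }b\text{ touch }\Lambda^*)$, which is summable over $(e,b)$ by Lemma \ref{lem:diag}(a).

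Suppose that $e$ is a level-one bridge in both. If opening $b$ adds a vertex $w$ to $K_e$, then the endpoints $x,x'$ of $b$ can be ordered so that $\{e^-\in\Lambda,\,x\in K\}$ and $\{x'\leftrightarrow w\}$ occur disjointly. By \eqref{eq:lasso} and BK, the contribution of each ordering is at most
\[
\Lip(f)\sum_{y,w}T(v,e^-)T(e^-,y)T(v,y)\,T(y,x)T(x',w)D(w,e^+).
\]
The sum of the last three factors over $b$ and $w$ is $\preceq T^3D(y,e^+)\preceq1$. The remaining sum over $e$ and $y$ is at most $MT^3(v,v)$.

Thus $\bE_p^\xi|\nabla_bY_e|\le\|f\|_\cB\Theta_v(e,b)$, where $\sum_{e,b}\Theta_v(e,b)\preceq1$ and $\Theta_v$ does not depend on $p$ or $W$. The same bound holds if $\omega$ is restricted to a finite edge set $E_k$, and $Y_e(\omega\cap E_k)\to Y_e(\omega)$ almost surely as $E_k\uparrow E$. Russo's formula on $E_k$ and dominated convergence give
\[
(\cL_p-\cL)f(\xi)=\int_{p_c}^p\sum_{e,b}\bE_t^\xi[\nabla_bY_e]\,dt.
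\]
This proves the first claim. The second follows from \eqref{eq:coupling} and dominated convergence, with $\cL'f(\xi)=\sum_{e,b}\bE^\xi[\nabla_bY_e]$.
\end{proof}

We now treat three limiting regimes together. Each has an \textbf{arm event} $\cA$ for a rooted cluster and a scale $\alpha\to0$.
\begin{enumerate}
\item[(H)] $p=p_c$ and $n\to\infty$. Here $\cA=\{H\ge n\}$ and $\alpha=1/n$.
\item[(I)] $p\downarrow p_c$. Here $\cA=\{|K|=\infty\}$ and $\alpha=p-p_c$.
\item[(G)] $p=p_c$, each vertex is independently green with probability $1-e^{-\lambda}$, and $\lambda\downarrow0$. Here $\cA$ is the event that $K$ contains a green vertex, and $\alpha=\sqrt\lambda$.
\end{enumerate}
Put $u(\xi)=\bP_p^\xi(\cA)$ and $a=\mu(u)$. For $k\in\mathbb Z$, define $\cA^{[k]}$ and $u^{[k]}$ by replacing $n$ with $n+k$ in (H), and by changing nothing in (I) and (G).

By \eqref{eq:KN} and \eqref{eq:mf}, we have $\|u\|_\infty\preceq\alpha$. We also have $u(v)\succeq\alpha$ for each $v\in V$. This follows from \eqref{eq:mf} in (I) and (G), and from \eqref{eq:rad} and Lemma \ref{lem:diag}(b) in (H). Next,
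\begin{equation}\label{eq:armtouch}
\bP_p^\xi(\cA,\ w\in K)\preceq\alpha D(v,w).
\end{equation}
Indeed, in (I) and (G), BK gives the bound $T^2(v,w)\|u\|_\infty$. In (H), either $N(w)\ge n/2$, or some bridge that turns away from $w$ has a far side of height at least $n/2-1$. Both cases are bounded by Lemma \ref{lem:diag}(c), using Markov's inequality for the first and the Markov property for the second. By \eqref{eq:armtouch} and the obstacle coupling, $u/\alpha$ is bounded in $\cB$.

Let $u_\ell(\mathbf v;W)$ be the probability that $v_1,\dots,v_\ell$ lie in distinct clusters of percolation on $G\setminus W$, each of which satisfies $\cA$. It is zero if some $v_i\in W$. Exploring the clusters in turn gives $u_\ell\le\|u\|_\infty^\ell$.

Let $X$ count the level-one bridges whose far side satisfies $\cA$, so that $\bE_p^\xi X=\cL_pu(\xi)$. For a set $\mathbf e$ of $\ell$ oriented edges, let $K_{\mathbf e}$ be the cluster of $v$ after they are deleted. Let $\mathcal E_{\mathbf e}$ be the event that these edges are open, their tails are doubly connected to $v$ in $K_{\mathbf e}$, and their heads are outside $K_{\mathbf e}$. They are all level-one bridges exactly when $\mathcal E_{\mathbf e}$ holds and the heads lie in distinct clusters off $W\cup K_{\mathbf e}$. By Lemma \ref{lem:diag}(a), for fixed $\ell$,
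\begin{equation}\label{eq:factorial}
\bE_p^\xi\binom X\ell=\sum_{\mathbf e}\bE_p^\xi\bigl[u_\ell(\mathbf e^+;W\cup K_{\mathbf e});\ \mathcal E_{\mathbf e}\bigr]\preceq\alpha^\ell.
\end{equation}
Since $\Lambda$ is finite, we have $u^{[1]}(\xi)=\bP_p^\xi(X\ge1)+r(\xi)$, where $r=0$ in (H) and (I), while in (G)
\begin{equation}\label{eq:r}
r(\xi)=\bE^\xi\bigl[(1-e^{-\lambda|\Lambda|})e^{-\lambda|K\setminus\Lambda|}\bigr]\preceq\alpha^2.
\end{equation}
The Bonferroni inequalities now give, uniformly in $\xi$,
\begin{equation}\label{eq:expand}
\cL_pu(\xi)-u^{[1]}(\xi)=\bE_p^\xi\binom X2-r(\xi)+O(\alpha^3)=O(\alpha^2).
\end{equation}

\begin{lemma}\label{lem:ratio}
In each regime $a\asymp\alpha$, and $u^{[k]}/a\to h$ boundedly for each fixed $k$.
\end{lemma}

\begin{proof}
Any sequence of parameters has a subsequence along which $u^{[k]}/\alpha\to g_k$ boundedly for every $k\in\mathbb Z$, with $\sup_k\|g_k\|_\cB<\infty$. By \eqref{eq:expand} and Lemma \ref{lem:deriv}, we have $\cL g_k=g_{k+1}\le g_k$. The monotone limits of $g_k$ as $k\to\pm\infty$ are therefore harmonic. They have the same $\mu$-integral, so they coincide by Theorem \ref{thm:liouville}. Hence $g_k=\mu(g_0)h$ for all $k$. Finally, $a/\alpha\to\mu(g_0)$, and $\mu(g_0)\asymp1$ because $u(v)\asymp\alpha$.
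\end{proof}

We next show that conditioning on the arm produces the same limiting cluster in all three regimes. A function of vertex sets $S$ with $D(v,S)<\infty$ is called Lipschitz if it is Lipschitz for the metric $D(v,S\triangle S')$. Changing $v$ gives an equivalent metric.

\begin{lemma}\label{lem:iic}
Fix $\xi=(v,W)$ and a sequence of parameters, indexed by $j$, in one of the regimes. Let $F_j$ be uniformly bounded, uniformly Lipschitz functions of vertex sets that converge pointwise to $F$. Then the following limits exist and agree:
\[
\lim_{j\to\infty}a^{-1}\bE_p^\xi[F_j(K);\cA]=\lim_{m\to\infty}\bE^\xi\sum_{N(e)=m}h(\xi_e)F(K_e).
\]
\end{lemma}

\begin{proof}
Fix $m$, and let $X_m$ count the level-$m$ bridges whose far side satisfies $\cA^{[-m]}$. Iterating \eqref{eq:expand} gives $\bE_p^\xi X_m-u(\xi)=O_m(\alpha^2)$. The event $\cA\cap\{X_m=0\}$ is null in (H) and (I), and has probability $O_m(\lambda)$ in (G). Hence $\bE_p^\xi|X_m-\one_\cA|=O_m(\alpha^2)$. Applying \eqref{eq:armtouch} to the far sides gives, for large $j$,
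\[
\Bigl|\bE_p^\xi[F_j(K)X_m]-\bE_p^\xi\sum_{N(e)=m}u^{[-m]}(\xi_e)F_j(K_e)\Bigr|\preceq\alpha\,\bE_p^\xi\sum_{N(e)=m}D^2(e^+,v),
\]
with a constant independent of $m$.

The probability that $e$ is a level-$m$ bridge is at most $J^m(v,e^+)$, where the matrix $J(x,y)=\sum_{y'\sim y}T(x,y')^2$ has bounded row sums. We may therefore use dominated convergence, together with \eqref{eq:coupling} and Lemma \ref{lem:ratio}, to obtain
\[
\limsup_{j\to\infty}\Bigl|a^{-1}\bE_p^\xi[F_j(K);\cA]-\bE^\xi\sum_{N(e)=m}h(\xi_e)F(K_e)\Bigr|\preceq\bE^\xi\sum_{N(e)=m}D^2(e^+,v).
\]
By \eqref{eq:heads}, the sum over $m$ of the right side is at most $TD^2(v,v)<\infty$. It therefore tends to zero as $m\to\infty$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:multi}
For every $\ell$, $\mathbf v$ and $W$ with $D(v_1,W)<\infty$, the ratio $u_\ell(\mathbf v;W)/a^\ell$ converges to a limit that is the same in all three regimes. This remains true if the event defining $u_\ell$ is weighted by $\prod_i\Phi(K_{v_i})$, for a fixed bounded Lipschitz function $\Phi$.
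\end{lemma}

\begin{proof}
We treat the weighted version, with $u_0=1$. For $v_1\notin W$, exploring the first cluster gives
\begin{equation}\label{eq:recursion}
u_\ell(\mathbf v;W)=\bE_p^{(v_1,W)}\bigl[\Phi(K)\,u_{\ell-1}(v_2,\dots,v_\ell;W\cup K);\ \cA\bigr].
\end{equation}
We claim that
\begin{equation}\label{eq:multilip}
|u_\ell(\mathbf v;W)-u_\ell(\mathbf v;W')|\le C_{\ell,\Phi}\,\alpha^\ell\sum_iD(v_i,W\triangle W').
\end{equation}
This is immediate if $v_1\in W\cup W'$, since $D(v_1,v_1)\ge1$. Otherwise use the obstacle coupling in \eqref{eq:recursion}. Apply the induction hypothesis when the clusters coincide, and \eqref{eq:armtouch} when they do not. Given \eqref{eq:multilip}, the lemma follows by induction on $\ell$ from Lemma \ref{lem:iic}, applied to $F_j(S)=\Phi(S)\,a^{1-\ell}u_{\ell-1}(v_2,\dots,v_\ell;W\cup S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:amp}]
Take $\ell=2$ in \eqref{eq:factorial} and divide by $a^2$. Each term converges, by Lemma \ref{lem:multi} and \eqref{eq:coupling}. Each is also at most a constant times the probability that both tails lie in $\Lambda^*$, which is summable. Thus $a^{-2}\bE_p^\xi\binom X2$ is uniformly bounded and converges to a function $Q(\xi)$ that does not depend on the regime. Define
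\[
\sigma=\mu(Q),\qquad\kappa=\mu(\cL'h),\qquad\beta=\int\bE^\xi|\Lambda|\,d\mu(\xi)\ge1.
\]
Integrating \eqref{eq:expand} and using $\mu\cL=\mu$, we get
\begin{equation}\label{eq:balance}
\mu\bigl((\cL_p-\cL)u\bigr)+\mu\bigl(u-u^{[1]}\bigr)+\mu(r)=(\sigma+o(1))a^2.
\end{equation}
In each regime only one term on the left is present.

In (H), \eqref{eq:balance} reads $a_n-a_{n+1}=(\sigma+o(1))a_n^2$. Hence $1/a_{n+1}-1/a_n\to\sigma$ and $1/(na_n)\to\sigma$. Since $a_n\asymp1/n$, we have $\sigma>0$.

In (I), the left side is $(\kappa+o(1))(p-p_c)a$ by Lemmas \ref{lem:deriv} and \ref{lem:ratio}. Hence $a/(p-p_c)\to\kappa/\sigma$. Since $a\asymp p-p_c$, we have $\kappa>0$.

In (G), the left side is $(\beta+o(1))\lambda$ by \eqref{eq:r} and dominated convergence. Hence $a\sim\sqrt{\beta\lambda/\sigma}$.

In all cases $u(v)\sim ah(v)$. This proves the formulas for the height and the percolation probability. It also gives $\bE[1-e^{-\lambda|K_v|}]\sim h(v)\sqrt{\beta\lambda/\sigma}$. The volume tail follows from Karamata's Tauberian theorem \cite[Section XIII.5]{Feller}, by which $\bE[1-e^{-\lambda Z}]\sim c\sqrt\lambda$ implies $\bP(Z\ge n)\sim c/\sqrt{\pi n}$.

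Finally, for $p<p_c$ let $f_p(\xi)=(p_c-p)\bE_p^\xi|K|$. By BK, $\bE_p^\xi[|K|;w\in K]\le T^2(v,w)\max_y\bE_p|K_y|$. So $f_p$ is bounded in $\cB$, by \eqref{eq:mf} and the obstacle coupling. The Markov property gives
\[
f_p(\xi)=(p_c-p)\bE_p^\xi|\Lambda|+\cL_pf_p(\xi).
\]
By Lemma \ref{lem:deriv}, any subsequential limit as $p\uparrow p_c$ is harmonic, and so equals $ch$ for some $c$. Integrate the identity against $\mu$ and divide by $p_c-p$. In the limit this gives $0=\beta-c\kappa$. Therefore $f_p\to\beta h/\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arms}]
Put $h_\ell(\mathbf v)=\lim u_\ell(\mathbf v;\emptyset)/a^\ell$. The two formulas follow from the asymptotics of $a$ just obtained. By \eqref{eq:recursion}, \eqref{eq:multilip} and \eqref{eq:armtouch},
\[
|h_\ell(\mathbf v)-h(v_1)h_{\ell-1}(v_2,\dots,v_\ell)|\le C_\ell\sum_{i\ge2}D^2(v_1,v_i).
\]
By \eqref{eq:tail}, $D^2(x,y)\to0$ as $d(x,y)\to\infty$. The last assertion follows by induction.
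\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tri}]
Condition on the set $Y$ of neighbours joined to $v$ by an open edge; its law is continuous in $p$. Let $Z$ count the infinite clusters of percolation on $G\setminus\{v\}$ that meet $Y$. Since $Z\le M$ and $\bP_p(Z\ge4)\preceq\eps^4$, we have $\bP_p(Z=3)=\bE_p\binom Z3+O(\eps^4)$. Now $\bE_p\binom Z3$ is the sum, over three-element subsets of $Y$, of the quantities $u_3(\,\cdot\,;\{v\})$ weighted by $\Phi(S)=1/\max\{1,|S\cap Y|\}$. The limit therefore exists by Lemma \ref{lem:multi}. By \cite[Corollary 5.6]{H20}, the probability is of order $\eps^3$ for at least one vertex, which gives positivity.
\end{proof}

\section{Cluster speed and the radius amplitude}\label{sec:radius}

It remains to convert the height estimates into estimates for the two radii. We do so by showing that both distances grow at deterministic speeds as functions of the level.

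\begin{thm}\label{thm:radius}
There exist constants $0<s\le\sint<\infty$ such that, for every $v\in V$,
\[
\bP_{p_c}(\rad(K_v)\ge n)\sim\frac{s\,h(v)}{\sigma n},\qquad\bP_{p_c}(\rad_{\mathrm{int}}(K_v)\ge n)\sim\frac{\sint h(v)}{\sigma n}.
\]
More generally, the probability that $K_{v_1},\dots,K_{v_\ell}$ are distinct and all have extrinsic radius at least $n$ is $(h_\ell(\mathbf v)+o(1))(s/(\sigma n))^\ell$. The same holds for the intrinsic radius with $\sint$ in place of $s$.
\end{thm}

\begin{thm}\label{thm:speed}
For every $v\in V$ and $\eps>0$,
\[
\lim_{n\to\infty}\bP_{p_c}\Bigl(\max_{y\in K_v}\Bigl|d(v,y)-\frac{s}{\sint}\dint(v,y)\Bigr|>\eps n\Bigm|\rad(K_v)\ge n\Bigr)=0.
\]
\end{thm}

Both theorems follow from the next proposition.

\begin{prop}\label{prop:lln}
There exist $0<s\le\sint<\infty$ with the following property. If $(\rho,s_\rho)$ is either $(d,s)$ or $(\dint,\sint)$, then for all $v\in V$ and $\eps,t>0$,
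\[
\bP^v\bigl(\text{some $y\in K$ has $N(y)\le tn$ and $|\rho(v,y)-s_\rho N(y)|>\eps n$}\bigr)=o(1/n).
\]
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:radius} and \ref{thm:speed} given Proposition \ref{prop:lln}]
Take $t=2/s_\rho$, $\eps<1/2$ and $n$ large. Outside the event in the proposition, the $\rho$-radius is at least $n$ if $s_\rho H\ge(1+\eps)n$, and is less than $n$ if $s_\rho H<(1-\eps)n$. By Theorem \ref{thm:amp}, the remaining range of $H$ has probability at most $(C\eps+o(1))/n$. Since $\eps$ is arbitrary, the events $\{\rho\text{-radius}\ge n\}$ and $\{H\ge n/s_\rho\}$ differ by an event of probability $o(1/n)$. This gives the one-arm formulas.

If the corresponding $\ell$-arm events differ, then one cluster lies in this exceptional event, and the other $\ell-1$ clusters are distinct from it and from each other and have intrinsic radius $\succeq n$. Exploring the exceptional cluster first and using \eqref{eq:KN} bounds the probability by $o(n^{-\ell})$. Theorem \ref{thm:arms} now completes the proof of Theorem \ref{thm:radius}.

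For Theorem \ref{thm:speed}, note that $\bP^v(H>tn\mid\rad(K_v)\ge n)\preceq1/t$. Apply the proposition to both metrics, let $n\to\infty$, and then let $t\to\infty$.
\end{proof}

We first prove the law of large numbers along the spine.

\begin{lemma}\label{lem:spinespeed}
There exist $0<s\le\sint<\infty$ such that, whenever $h(\xi)>0$, we have $d(v_0,v_n)/n\to s$ and $t_n/n\to\sint$ almost surely under $\bQ^\xi$.
\end{lemma}

\begin{proof}
Let $F$ be a $[0,1]$-valued function of $(v_i,t_i)_{i\le m}$. For a bridge $e$ of level at least $m$, write $F(e)$ for its value on the first $m$ bridges leading to $e$. Since $U_z1\to h$ boundedly, \eqref{eq:spine} gives
\[
h(\xi)\bQ^\xi[F]=\lim_{z\uparrow1}(1-z)\,\bE^\xi\sum_{N(e)\ge m}z^{N(e)}F(e),
\]
where the left side is read as zero if $h(\xi)=0$. In the obstacle coupling, the sums on the right agree whenever the clusters coincide. By \eqref{eq:touch}, the measures $h(\xi)\bQ^\xi$ for $\xi=(v,W)$ and $\xi=(v,W')$ thus differ by at most $CD(v,W\triangle W')$ on every cylinder event of $(v_i,t_i)_{i\ge0}$. The constant does not depend on $m$, so the bound extends to all events of this sequence.

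Let $\mathcal S$ be the event that $\lim_nd(v_0,v_n)/n$ exists and lies in a given interval, or the analogous event for $t_n/n$. It is invariant under automorphisms and under restarting the spine at time one. Hence $\xi\mapsto h(\xi)\bQ^\xi(\mathcal S)$ lies in $\cB$ and is harmonic. By Theorem \ref{thm:liouville}, $\bQ^\xi(\mathcal S)$ does not depend on $\xi$. By L\'evy's zero-one law, it equals $0$ or $1$.

The probability measure $h\,d\mu$ is stationary for the spine modulo automorphisms. Under this initial law, $d(v_m,v_n)$ and $t_n-t_m$ are stationary subadditive arrays. They are integrable by Lemma \ref{lem:diag}(a), since a level-one bridge has $\dint(v,e^+)\le|\Lambda|$. Kingman's subadditive ergodic theorem shows that both limits exist and are finite almost surely. By the previous paragraph, they exist from every initial state and equal constants $s\le\sint$.

Finally, by \eqref{eq:spine} and \eqref{eq:decay}, we have $\bQ^v(d(v,v_n)\le\eta n)\preceq|B(v,\eta n)|e^{-cn}$. This tends to zero for small $\eta>0$, so $s>0$.
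\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lln}]
Fix a small $\delta>0$ and an integer $I>t/\delta$, and let $m=\lceil\delta n\rceil$. By Lemma \ref{lem:ratio} and Theorem \ref{thm:amp}, the functions
\[
f_m(\xi)=\bigl|m\bP^\xi(H\ge m)-h(\xi)/\sigma\bigr|
\]
converge boundedly to zero, and hence uniformly on compact subsets of $\cX$. The tightness in Lemma \ref{lem:compact} gives $\Sigma_{Im}f_m(v)=o(m)$. We can therefore choose deterministic levels $k_i\in[im,(i+1)m)$, for $1\le i<I$, such that $\cL^{k_i}f_m(v)\to0$ as $n\to\infty$.

Call a bridge $e$ \emph{bad} if its far side has height at least $m$ and $|\rho(v,e^+)-s_\rho N(e)|>m$. Write $\rho_k$ for $d(v_0,v_k)$ or $t_k$, according to the choice of $\rho$. The expected number of bad bridges of level $k_i$ is at most
\[
\frac1m\Bigl[\cL^{k_i}f_m(v)+\frac{h(v)}{\sigma}\,\bQ^v\bigl(|\rho_{k_i}-s_\rho k_i|>m\bigr)\Bigr],
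\]
which is $o(1/n)$ by Lemma \ref{lem:spinespeed}.

Next, let $x$ range over $v$ and the heads of the bridges of level at most $Im$. By Lemma \ref{lem:diag}(b) and the Markov property, the following holds outside an event of probability at most $\Sigma_{Im}1(v)e^{-3m}=o(1/n)$. For every such $x$, each vertex $y$ of the corresponding far side (or of $K$, if $x=v$) with $N(y)\le N(x)+3m$ satisfies $\dint(x,y)\le3Lm$.

Suppose that this holds and that no level $k_i$ contains a bad bridge. Let $y\in K$ have $N(y)\le tn$. If $N(y)<3m$, put $x=v$. Otherwise put $i=\lfloor N(y)/m\rfloor-2$, and let $x$ be the head of the level-$k_i$ bridge beyond which $y$ lies. In the latter case $m<N(y)-N(x)<3m$, so the far side of this bridge has height at least $m$. In both cases $|\rho(v,x)-s_\rho N(x)|\le m$, and hence
\[
|\rho(v,y)-s_\rho N(y)|\le(1+3L+3s_\rho)m.
\]
This is at most $\eps n$ for all large $n$, provided that $\delta$ was chosen small enough.
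\end{proof}

\begin{thebibliography}{99}
\bibitem{AN} M.~Aizenman and C.~M.~Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36 (1984), 107--143.
\bibitem{BA} D.~J.~Barsky and M.~Aizenman. Percolation critical exponents under the triangle condition. \emph{Ann. Probab.} 19 (1991), 1520--1536.
\bibitem{BH} A.~Blanc-Renaudie and T.~Hutchcroft. Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387, 2026.
\bibitem{CCFK} M.~Cabezas, D.~A.~Croydon, A.~Fribergh and N.~Kawamoto. Range convergence and sharp one-arm asymptotics for the critical percolation cluster in high dimensions. arXiv:2607.24561, 2026.
\bibitem{DF} W.~Doeblin and R.~Fortet. Sur des cha\^ines \`a liaisons compl\`etes. \emph{Bull. Soc. Math. France} 65 (1937), 132--148.
\bibitem{Feller} W.~Feller. \emph{An Introduction to Probability Theory and Its Applications}, Vol.~II, 2nd ed. Wiley, 1971.
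\bibitem{Grimmett} G.~Grimmett. \emph{Percolation}, 2nd ed. Springer, 1999.
\bibitem{HS} T.~Hara and G.~Slade. Mean-field critical behaviour for percolation in high dimensions. \emph{Comm. Math. Phys.} 128 (1990), 333--391.
\bibitem{HJ} R.~van der Hofstad and A.~A.~J\'arai. The incipient infinite cluster for high-dimensional unoriented percolation. \emph{J. Stat. Phys.} 114 (2004), 625--663.
\bibitem{H19} T.~Hutchcroft. Percolation on hyperbolic graphs. \emph{Geom. Funct. Anal.} 29 (2019), 766--810.
\bibitem{H20} T.~Hutchcroft. The $L^2$ boundedness condition in nonamenable percolation. \emph{Electron. J. Probab.} 25 (2020). arXiv:1904.05804.
\bibitem{JS} A.~Joffe and F.~Spitzer. On multitype branching processes with $\rho\le1$. \emph{J. Math. Anal. Appl.} 19 (1967), 409--430.
\bibitem{Kesten} H.~Kesten. The incipient infinite cluster in two-dimensional percolation. \emph{Probab. Theory Related Fields} 73 (1986), 369--394.
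\bibitem{KN} G.~Kozma and A.~Nachmias. The Alexander--Orbach conjecture holds in high dimensions. \emph{Invent. Math.} 178 (2009), 635--654.
\bibitem{OAI} OpenAI. Nonuniqueness of percolation on nonamenable quasi-transitive graphs. Preprint, 24 September 2026, \texttt{github.com/openai/math}.
\end{thebibliography}

\end{document}
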